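\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Cone}{\mathbf{C}}
\newcommand{\E}{\mathcal{E}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\title{Dynamical stability and a strong half-space theorem\\ for entire minimal graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We first show that every entire minimal graph, in every dimension, is dynamically stable under mean curvature flow. Any continuous perturbation that vanishes at infinity, however large, has a unique graphical evolution, which converges to a vertical translate of the graph. We then prove that two disjoint entire minimal graphs over $\R^8$, the first dimension with nonflat examples, are vertical translates of each other. This leads to a Liouville theorem for ancient flows and to stability under all bounded perturbations. The latter results also hold in higher dimensions for graphs asymptotic to a cylinder over a regular, strictly stable and strictly minimizing cone.
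\end{abstract}

\tableofcontents

\section{Introduction}

A family of hypersurfaces in $\R^{n+1}$ is a mean curvature flow when each point moves with the mean curvature vector. For the graphs $M_t$ of functions $u(\cdot,t):\R^n\to\R$, this is the equation
\begin{equation}\label{MCF}
u_t=\sqrt{1+|Du|^2}\,\dv\Big(\frac{Du}{\sqrt{1+|Du|^2}}\Big).
\end{equation}
Its equilibria are the entire solutions of the minimal surface equation
\begin{equation}\label{MSE}
\dv\Big(\frac{Dv}{\sqrt{1+|Dv|^2}}\Big)=0 .
\end{equation}
These are affine for $n\le7$, by a line of work that ends with Simons \cite{Simons}. For $n\ge8$, nonaffine solutions were found by Bombieri, De Giorgi and Giusti \cite{BDG}, and further examples by Simon \cite{Simon89}.

Ecker and Huisken \cite{EH89,EH91} solved \eqref{MCF} for all time from locally Lipschitz data, with no growth condition. Clutterbuck, Schn\"urer and Schulze \cite{CSS} treated continuous data, and showed that hyperplanes and bowl solitons attract all perturbations that vanish at infinity. Related stability theorems were proved by Clutterbuck and Schn\"urer \cite{CS} for flows out of mean convex cones, and by Park \cite{Park} for convex translators.

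To our knowledge, the corresponding problem has remained open for every nonaffine solution of \eqref{MSE}.
\begin{itemize}
\item If an entire minimal graph is perturbed, does the flow bring it back?
\end{itemize}
The results above use explicit barriers, convexity or a classification, and none of these is available for a general entire minimal graph. Our first theorem answers the question with no assumption on the graph.

\begin{theorem}\label{A}
Let $n\ge2$, and let $v$ solve \eqref{MSE} on $\R^n$. Let $u_0\in C^0(\R^n)$ satisfy $u_0(x)-v(x)\to0$ as $|x|\to\infty$. Then \eqref{MCF} has exactly one solution $u\in C^\infty(\R^n\times(0,\infty))\cap C^0(\R^n\times[0,\infty))$ with initial value $u_0$, and there is $c\in\R$ such that
\[
\lim_{t\to\infty}u(\cdot,t)=v+c\quad\text{in }C^\infty_{loc}(\R^n).
\]
Moreover $c=0$ whenever
\begin{equation}\label{infinite}
\int_{\R^n}\frac{dx}{\sqrt{1+|Dv|^2}}=\infty .
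\end{equation}
\end{theorem}

\begin{remark}\label{growth}
Condition \eqref{infinite} holds if $\osc_{|x|\le R}v=O(R^{n+1})$ along some sequence $R\to\infty$. This includes the examples of \cite{BDG}, which grow at most cubically. We do not know whether \eqref{infinite} can fail. The uniqueness assertion involves no growth condition on $u$; for other uniqueness results see Daskalopoulos and S\'aez \cite{DS}.
\end{remark}

We next consider perturbations that are only bounded. One must then know which equilibria lie between $v-C$ and $v+C$. This is a half-space problem: must two disjoint entire minimal graphs be vertical translates? The strong half-space theorem of Hoffman and Meeks \cite{HM} answers this in $\R^3$ for all properly immersed minimal surfaces. It fails for general minimal hypersurfaces in higher dimensions, where the catenoid lies in a slab. For graphs, Bombieri, De Giorgi and Miranda \cite{BDM} gave a positive answer when one of the two is a hyperplane. We solve the problem for $n=8$, and for larger $n$ under the following condition on the tangent cylinder, which is of the type studied in \cite{Simon89}.

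\begin{definition}\label{R}
An entire solution of \eqref{MSE} is \emph{regular at infinity} if its graph has a unique tangent cone at infinity $\Cone\times\R$, and the cone $\Cone\subset\R^n$ is smooth away from the origin, strictly stable, and strictly minimizing in the sense of \cite{HS}.
\end{definition}

The examples of \cite{BDG} are regular at infinity in every even dimension $n\ge8$, with $\Cone$ a Simons cone.

\begin{theorem}\label{B}
Let $v$ and $\tilde v$ solve \eqref{MSE} on $\R^n$. Assume that $n\le8$, or that $v$ is regular at infinity. If $\tilde v-v$ is bounded from above or from below, then it is constant.
\end{theorem}

The parabolic form of this theorem gives stability under all bounded perturbations.

\begin{theorem}\label{C}
Let $v$ solve \eqref{MSE} on $\R^n$. Assume that $n\le8$, or that $v$ is regular at infinity.
\begin{enumerate}
\item[(i)] If $u$ is a smooth solution of \eqref{MCF} on $\R^n\times(-\infty,0]$ and $u-v$ is bounded, then $u-v$ is constant.
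\item[(ii)] If $u_0\in C^0(\R^n)$ and $u_0-v$ is bounded, then every solution $u$ of \eqref{MCF} with initial value $u_0$ satisfies $|u-v|\le\sup|u_0-v|$ and
\[
\lim_{t\to\infty}\big(u(\cdot,t)-u(0,t)\big)=v-v(0)\quad\text{in }C^\infty_{loc}(\R^n).
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The normalization in (ii) cannot be dropped in general, since $u(0,t)$ may oscillate even when $v=0$; see \cite{NT}. For $n=8$, theorems \ref{B} and \ref{C} assume neither strict stability nor strict minimality of the tangent cones. For $n\ge9$ we do not prove them without the hypothesis of definition \ref{R}.
\end{remark}

\subsection*{Outline of the proof strategy}
The vertical translates of a minimal graph form a foliation, whose unit normal is a calibration. The area of $M_t$ relative to this calibration decreases. This is a simple instance of the relative energy inequalities of Fischer, Hensel, Laux and Simon \cite{FHLS}. We combine it with the evolution of a weighted $L^2$ norm of $u-v$. The only error term is controlled by the two dissipations, and no curvature of the minimal graph enters. This proves theorem \ref{A}.

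For theorem \ref{B}, we join the two graphs by solutions of Dirichlet problems, and prove a uniform Harnack inequality for the linearized equation $\dv(\nu^2\nabla z)=0$ on each of them. Here $\nu$ is the vertical component of the unit normal. Following Simon \cite{Simon89}, we regard $\nu$ as a Jacobi field on the tangent cylinder. The difficulty is that $\nu^2$ could concentrate along the singular axis, and so carry information from infinity along it. When $n=8$, the eigenvalue estimate of Simons excludes this on at least half of the horizontal slices. That suffices for exponential decay of the energy along the axis. The final iteration is modeled on proofs of the boundary Harnack inequality, such as that of De Silva and Savin \cite{DSS}.

For theorem \ref{C} we use the scheme of Park \cite{Park}. Two translates of the equilibrium trap the flow, its forward limits are eternal, and their bounded displacement determines their speed. In place of Hamilton's Harnack inequality, which needs convexity, we use a local form of our energy estimates and the strong maximum principle.

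Section \ref{prelim} fixes notation and recalls known results. Theorems \ref{A}, \ref{B} and \ref{C} are proved in sections \ref{decaying}, \ref{halfspace} and \ref{bounded}, respectively.

\section{Notations and preliminaries}\label{prelim}

Points of $\R^{n+1}$ are written $X=(x,y)\in\R^n\times\R$. We put $e=(0,1)$, call $\{x=0\}$ the \emph{axis}, and write $B_R(X)$ for balls in $\R^{n+1}$.

\begin{definition}
For a function $f$ of $x$ we set
\[
W_f=\sqrt{1+|Df|^2},\qquad N_f=\frac{(-Df,1)}{W_f},\qquad \nu_f=N_f\cdot e=\frac1{W_f}.
\]
For a solution $u$ of \eqref{MCF} we write $H=\dv(Du/W_u)$ and $d\mu=W_u\,dx$, so that $u_t\,dx=H\,d\mu$. Functions of $x$ are extended to $\R^{n+1}$ independently of $y$. In integrals over $M_t$, functions of $X$ are evaluated at $(x,u(x,t))$.
\end{definition}

We use the following facts about \eqref{MCF}.
\begin{enumerate}
\item[(F1)] Every continuous initial function has a solution for all time \cite{EH91,CSS}. On compact sets, solutions are bounded in terms of local bounds for the initial function. All their derivatives are locally bounded for $t>0$, and up to $t=0$ for smooth flows with smooth data \cite{EH91}. If $\omega$ is the oscillation of $u$ on $\{|x'-x|\le r\}\times[t-r^2,t]$, then $|Du(x,t)|\le\exp(C(1+\omega/r)^2)$ \cite{CM}.
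\item[(F2)] For $0\le t\le R^2/2n$ one has $\mathcal H^n(M_t\cap B_R)\le8\,\mathcal H^n(M_0\cap B_{2R})$ \cite[Chapter 4]{Ecker}.
\end{enumerate}

A minimal graph over a ball minimizes area in the cylinder over that ball. We use the compactness and regularity theory of area minimizing boundaries \cite{Giusti}, together with the following results.
\begin{enumerate}
\item[(M1)] Every tangent cone at infinity of a nonaffine entire minimal graph has the form $\Cone\times\R$, with $\Cone\subset\R^n$ a nonflat minimizing cone. For $n=8$, $\Cone$ is smooth away from the origin \cite{Giusti}.
\item[(M2)] The regular set of a minimizing boundary in $\R^{n+1}$ is connected. If two such boundaries bound nested sets, then they are equal or disjoint \cite{BG,Simon87}.
\item[(M3)] A positive superharmonic function on a minimizing boundary satisfies $\inf\ge c(n)\cdot\text{mean}$ on every extrinsic ball centered on the boundary, provided a fixed multiple of the ball lies in the domain \cite{BG}. This applies to $\nu_f$ on a minimal graph, which is a Jacobi field: $\Delta\nu_f+|A|^2\nu_f=0$.
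\item[(M4)] Let $\Cone\subset\R^n$ be a nonflat minimizing cone of dimension $m=n-1$ with smooth link $\Gamma$. Let $\mu_1$ be the largest eigenvalue of $\Delta_\Gamma+|A_\Gamma|^2$. Then $m-1\le\mu_1\le(m-2)^2/4$ \cite{Simons}. We denote by $\gamma_1\le\gamma_2$ the roots of $\gamma(m-2-\gamma)=\mu_1$. Strict stability means $\gamma_1<\gamma_2$. For $n=8$ we have $\gamma_2\le3$.
\item[(M5)] For $\Cone$ as in (M4), every minimizing boundary $S\ne\Cone$ on one side of $\Cone$ is smooth. It is asymptotic to $\Cone$ and unique on that side up to dilation, and $\psi_S=|x\cdot N_S|$ is a positive Jacobi field. If $\Cone$ is strictly stable and strictly minimizing, then $\psi_S$ is comparable to $|x|^{-\gamma_1}$ \cite{HS}. In that case, a complete embedded minimal hypersurface on one side of $\Cone\times\R$, whose density at infinity is less than twice that of $\Cone$, has the form $S\times\R$ \cite{ES}.
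\end{enumerate}

We record two consequences.

\begin{lemma}\label{poly}
Let $v$ be an entire solution of \eqref{MSE}, and put $\langle x\rangle=1+|(x,v(x))|$. There are $C$ and $p\ge n$ such that
\[
W_v(x)\le C\langle x\rangle^n,\qquad |DN_v(x)|\le C\langle x\rangle^p,\qquad \osc_{|x'-x|\le\langle x\rangle^{-n}/C}v\le1 .
\]
\end{lemma}

\begin{proof}
The graph has area at most $CR^n$ in $B_R$, and the integral of $\nu_v$ over this part is bounded below for large $R$. So (M3) gives the first bound, which implies the third. The interior curvature estimate of \cite{EH91}, applied to the static flow, bounds $|A|$ by $C\sup W_v^2$, the supremum being taken over a unit ball of $\R^{n+1}$. This gives the second bound.
\end{proof}

\begin{lemma}\label{epsreg}
There are $\varepsilon,\theta>0$, depending only on $n$, with the following property. Let $X_0\in M_{t_0}$, let $P$ be a unit vector, and suppose that
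\[
\int_{t_0-R^2}^{t_0}\int_{M_t\cap B_R(X_0)}|N_u-P|^2\,d\mu\,dt\le\varepsilon R^{n+2}.
\]
Then in $B_{\theta R}(X_0)\times[t_0-\theta^2R^2,t_0]$ the flow is a single graph over $P^\perp$, with gradient at most $1$ and scale invariant bounds for all higher derivatives.
\end{lemma}

\begin{proof}
Take $R=1$ and a sequence of flows with $\varepsilon\to0$. For any ball $B_\rho\subset B_1(X_0)$, the divergence theorem on the subgraph gives $\int_{M_t\cap B_\rho}N_u\cdot P\,d\mu\le\omega_n\rho^n$. Since $1=N_u\cdot P+|N_u-P|^2/2$, along a subsequence all area ratios are at most $1+o(1)$ at almost every time. The localized monotonicity formula \cite{Ecker} and White's regularity theorem \cite{White} give uniform curvature bounds near $(X_0,t_0)$. The limit has normal $P$. It has only one sheet, because consecutive sheets of a boundary have opposite orientations.
\end{proof}

\section{Dynamical stability under decaying perturbations}\label{decaying}

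In this section $v$ is any entire solution of \eqref{MSE}, with graph $\Sigma$. We derive two evolution formulas, apply them to compactly supported perturbations, and obtain theorem \ref{A} by approximation.

For a solution $u$ of \eqref{MCF}, put
\[
w=u-v,\qquad q=1-N_u\cdot N_v=\tfrac12|N_u-N_v|^2,\qquad \xi=\frac{Du}{W_u}-\frac{Dv}{W_v}.
\]
The horizontal part of $N_u-N_v$ is $-\xi$, and $W_uN_u-W_vN_v=(-Dw,0)$. Hence
\begin{equation}\label{algebra}
\dv\xi=H,\qquad \xi\cdot Dw=(W_u+W_v)q,\qquad \xi\cdot Du=W_uq-(\nu_u-\nu_v).
\end{equation}
The middle identity is classical; see \cite{CK}. Since $\dv N_v=0$ in $\R^{n+1}$, we also have
\begin{equation}\label{area}
\mathcal H^n(M_t\cap B_\rho)\le C\rho^n+\int_{M_t\cap B_\rho}q\,d\mu .
\end{equation}

\begin{lemma}\label{identities}
Let $\zeta\ge0$ be a smooth function of $(X,t)$, compactly supported in $X$. Then
\begin{equation}\label{energy}
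\frac d{dt}\int\zeta q\,d\mu=\int\big(\zeta_tq-\zeta H^2+H(N_u-N_v)\cdot D\zeta\big)\,d\mu .
\end{equation}
In particular, for $\zeta=\eta^2$,
\begin{equation}\label{energy2}
\frac d{dt}\int\eta^2q\,d\mu+\frac12\int\eta^2H^2\,d\mu\le\int\big(2\eta\eta_t+4|D\eta|^2\big)q\,d\mu .
\end{equation}
Suppose next that $\zeta$ does not depend on $t$. Let $g(s)=s$ or $g(s)=1$, and set
\[
F(t)=\int\nu_v(x)\int_0^{w(x,t)}\zeta(x,v(x)+s)\,g(s)\,ds\,dx .
\]
Then
\begin{multline}\label{L2}
\Big|F'+g'\int\zeta(W_u+W_v)q\,dx\Big|\\
\le\sup|g(w)|\Big(\int\zeta\sqrt{2q}\,|H|\,d\mu+\int|D\zeta|q\,d\mu+3\int|D\zeta|\sqrt q\,dx\Big).
\end{multline}
\end{lemma}

\begin{proof}
The normal velocity is $HN_u$, so
\[
\frac d{dt}\int\zeta\,d\mu=\int(\zeta_t+HN_u\cdot D\zeta-\zeta H^2)\,d\mu .
\]
The integral $\int\zeta N_u\cdot N_v\,d\mu$ equals the integral of $N_v\cdot D\zeta$ over the subgraph of $u$. Its derivative is therefore $\int(\zeta_tN_u\cdot N_v+HN_v\cdot D\zeta)\,d\mu$. Subtraction gives \eqref{energy}, and Young's inequality gives \eqref{energy2}.

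For the last statement, write
\[
F'=\int\zeta g(w)\nu_vH\,d\mu=\int\zeta g(w)\dv\xi\,dx+\int\zeta g(w)(\nu_v-\nu_u)H\,d\mu .
\]
Integrate the first term by parts, noting that $D[\zeta(x,u)]=D_x\zeta+\zeta_yDu$. Then \eqref{L2} follows from \eqref{algebra}, because $|\xi|$ and $|\nu_u-\nu_v|$ are at most $\sqrt{2q}$.
\end{proof}

The next lemma replaces a comparison principle at infinity. We call a solution \emph{smooth} if it is smooth up to $t=0$.

\begin{lemma}\label{barrier}
Let $u$ be a solution with continuous initial value $u_0$, and let $\bar u_0\ge u_0$ be smooth. Then some smooth solution $\bar u$ with initial value $\bar u_0$ satisfies $\bar u\ge u$. The same holds with the inequalities reversed.
\end{lemma}

\begin{proof}
Choose smooth $\phi_j\ge\bar u_0$ on $\{|x|\le j\}$ that equals $\bar u_0$ for $|x|\le j-1$. Near $|x|=j$, let it equal a constant larger than the maximum of $u$ on $\{|x|=j\}\times[0,j]$. The solution of the Dirichlet problem with initial and boundary data $\phi_j$ exists by \cite{Huisken}, and lies above $u$ for $t\le j$. By (F1), a subsequence converges.
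\end{proof}

\begin{lemma}\label{compact}
Let $u$ be a smooth solution for which $w(\cdot,0)$ has compact support, and let $\E(t)=\int_{M_t}q\,d\mu$. For all $T$ and $k$, as $R\to\infty$,
\begin{equation}\label{tails}
\sup_{t\le T}\int_{M_t\setminus B_R}q\,d\mu+\int_0^T\!\!\int_{M_t\setminus B_R}H^2\,d\mu\,dt=O(R^{-k}).
\end{equation}
Consequently,
\begin{equation}\label{dissipation}
\E(T)+\int_0^T\!\!\int H^2\,d\mu\,dt=\E(0).
\end{equation}
\end{lemma}

\begin{proof}
For large $R$, (F2) bounds $\int_{B_{4R}}q\,d\mu$ by $CR^n$ on $[0,T]$. Initially $q=0$ outside $B_{R/2}$. Choose finitely many nested annuli between $B_{4R}\setminus B_{R/2}$ and $B_{2R}\setminus B_R$, and apply \eqref{energy2} with a time independent cutoff for each consecutive pair. Each application gains a factor $CT/R^2$. Summing over dyadic $R$ gives \eqref{tails}. Letting $\zeta\uparrow1$ in \eqref{energy} gives \eqref{dissipation}.
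\end{proof}

\begin{lemma}\label{trap}
Every solution with $|u_0-v|\le C_0$ satisfies $|u-v|\le C_0$. If $u$ is as in lemma \ref{compact}, then $w(x,t)\to0$ as $|x|\to\infty$, uniformly for $t\le T$. In particular, such a solution is determined by its initial value.
\end{lemma}

\begin{proof}
By \eqref{dissipation}, applied with $v\pm C_0$ in place of $v$, every smooth solution starting from $v\pm C_0$ is static. So the first assertion follows from lemma \ref{barrier}.

For the second, let $X_0\in M_{t_0}$, with $t_0\le T$ and $R=|X_0|$ large. Near $X_0$ the flow extends smoothly to negative times by $\Sigma$. Put $\sigma=R^{-p-1}$, with $p$ from lemma \ref{poly}. Then $N_v$ is within $C/R$ of a constant on $B_\sigma(X_0)$. By \eqref{area} and \eqref{tails}, lemma \ref{epsreg} applies at scale $\sigma$. So the first derivatives of $H$ and $q$ near $(X_0,t_0)$ are bounded by a fixed power of $R$.

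Interpolation with \eqref{tails} shows that $H$ and $q$ are $O(R^{-k})$ at $(X_0,t_0)$, for every $k$. Since $\nu_v\ge R^{-n}/C$, we obtain $\nu_u\ge\nu_v/2$ there. Thus $u_t=H/\nu_u\to0$ as $|x|\to\infty$, uniformly for $t\le T$, and we integrate in time.

The difference of two such solutions with the same initial value tends to zero at infinity. It therefore vanishes, by the maximum principle.
\end{proof}

\begin{proof}[Proof of theorem \ref{A} and remark \ref{growth}]
Assume first that $u$ is as in lemma \ref{compact}, with $|w|\le C_0$. Integrate \eqref{L2} in time with $g(s)=s$, and let $\zeta\uparrow1$. The terms containing $D\zeta$ disappear by \eqref{tails}. Using $C_0\sqrt{2q}\,|H|\le q/2+C_0^2H^2$ and \eqref{dissipation}, we obtain
\begin{equation}\label{main}
\int\nu_vw(\cdot,T)^2\,dx+\int_0^T\E(t)\,dt\le\int\nu_vw(\cdot,0)^2\,dx+2C_0^2\,\E(0).
\end{equation}
Since $\E$ is nonincreasing, $\E(t)=o(1/t)$. By (F1), every sequence $t_j\to\infty$ has a subsequence along which $u(\cdot,t_j)$ converges in $C^\infty_{loc}$. The limit has $q=0$, so it equals $v+c$ for a constant $c$.

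If \eqref{infinite} holds, then \eqref{main} and Fatou's lemma give $c=0$. Otherwise we use \eqref{L2} with $g=1$, which gives
\[
\Big|\int\nu_v\big(w(\cdot,t_2)-w(\cdot,t_1)\big)\,dx\Big|\le\int_{t_1}^{t_2}\!\!\int(q+H^2)\,d\mu\,dt .
\]
By \eqref{dissipation} and \eqref{main}, $\int\nu_vw\,dx$ has a limit as $t\to\infty$. By dominated convergence this limit is $c\int\nu_v\,dx$. In both cases $c$ does not depend on the sequence.

Now let $u_0$ be as in the theorem, and let $u$ be any solution; one exists by (F1). Choose smooth $u_0^\varepsilon$ with $|u_0-u_0^\varepsilon|\le\varepsilon$ and $u_0^\varepsilon-v$ compactly supported. Let $u^\varepsilon$ be its unique smooth solution, and let $v+c_\varepsilon$ be its limit. Lemmas \ref{barrier} and \ref{trap} give $|u-u^\varepsilon|\le\varepsilon$. Hence $u$ is unique, the constants $c_\varepsilon$ converge to some $c$, and $u(\cdot,t)\to v+c$ locally uniformly. The convergence is smooth by (F1).

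Finally, integration by parts in \eqref{MSE} gives
\[
\int_{|x|\le R}W_v\,dx\le CR^n+CR^{n-1}\osc_{|x|\le R}v .
\]
If the oscillation is $O(R^{n+1})$, the Cauchy--Schwarz inequality bounds $\int_{R/2\le|x|\le R}\nu_v\,dx$ from below by a positive constant. Summing over disjoint annuli proves \eqref{infinite}.
\end{proof}

\section{The strong half-space theorem}\label{halfspace}

Throughout this section, $v_-\le v_+$ are entire solutions of \eqref{MSE} and $v_-$ is not affine. We assume that $n=8$ or that $v_-$ is regular at infinity, and we put $m=n-1$.

We call $M$ \emph{$R$-admissible} if it is the graph of a solution $f$ of \eqref{MSE} on $\{|x|<R^2\}$ with $v_-\le f\le v_+$. We write $\nu=\nu_f$. A function $z\nu$ is a Jacobi field on $M$ exactly when
\begin{equation}\label{linear}
\dv_M(\nu^2\nabla z)=0 .
\end{equation}
Constants may depend on $v_\pm$, but not on $M$ or $R$. Theorem \ref{B} will follow from the next statement.

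\begin{proposition}[Harnack inequality]\label{harnack}
There is $C$ such that, for all large $R$, every positive solution of \eqref{linear} on an $R$-admissible graph $M$ satisfies
\[
\sup z\le C\inf z\quad\text{on }M\cap\{|x|\le R,\ |y|\le R\}.
\]
\end{proposition}

We begin with the geometry of admissible graphs.

\begin{lemma}\label{limits}
Let $M_j$ be $R_j$-admissible, let $r_j\to\infty$ with $r_j\le R_j^{3/2}$, and let $y_j\in\R$. Suppose that $(M_j-y_je)/r_j$ converges to a nonempty minimizing boundary $M_\infty$. Away from the axis, $M_\infty$ is smooth and connected, and the convergence is smooth. If $M_\infty$ meets the axis, it is a tangent cone at infinity of the graph of $v_-$. If $v_-$ is regular at infinity, then $M_\infty$ is $\Cone\times\R$ or $S\times\R$, with $S$ as in (M5).
\end{lemma}

\begin{proof}
Pass to a subsequence along which the graphs of $v_\pm$, scaled by $1/r_j$, converge. The limits are ordered and contain the origin. By (M1) and (M2), both are the same cylinder $\Cone\times\R$. If $y_j/r_j$ is bounded, then $M_\infty=\Cone\times\R$.

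If $y_j/r_j\to+\infty$, the limit of the rescaled epigraphs contains the limit of the epigraphs of $v_+$. So $M_\infty$ lies on one side of $\Cone\times\R$. The same holds if $y_j/r_j\to-\infty$. By (M2), $M_\infty$ is equal to $\Cone\times\R$ or disjoint from it.

Suppose it is disjoint. If the vertical component of its normal vanishes identically, then $M_\infty=S\times\R$, which is smooth by (M5). Otherwise (M3) bounds $\nu$ from below on compact sets, uniformly in $j$, and the interior estimates show that $M_\infty$ is smooth. By (M2), its tangent cone at infinity is $\Cone\times\R$. So (M5) gives the last assertion. Connectedness follows from (M2), since the axis has dimension one.
\end{proof}

For an admissible graph $M$, define
\[
T_\lambda(r,y)=M\cap\{(x,y'):r/\lambda<|x|<\lambda r,\ |y'-y|<\lambda r\},\qquad T=T_2 .
\]
We call $(r,y)$ \emph{active} if $T(r,y)\neq\emptyset$. By the maximum principle, a level set of $f$ that meets one sphere $|x|=\text{const}$ meets every larger one. Thus, if $(r,y)$ is active, so is $(r',y)$ for $r'\ge r$, and so is $(r',y')$ when $r'\ge2r$ and $|y'-y|\le r'$.

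All radii below are at most $R^{3/2}$. Because $v_-\le f\le v_+$, the radii of active pairs with $|y|\ge R/8$ tend uniformly to infinity as $R\to\infty$.

\begin{lemma}\label{boxes}
There are $L\ge8$, $C$ and $r_0$ such that the following hold for every active $(r,y)$ with $r\ge r_0$.
\begin{enumerate}
\item[(i)] If $h$ is Lipschitz and $h_{r,y}$ is its mean over $T_8(r,y)$, then
\[
\int_{T_8(r,y)}|h-h_{r,y}|^2\le Cr^2\int_{T_L(r,y)}|\nabla h|^2 .
\]
\item[(ii)] On $T_{2L}(r,y)$ one has $|A|\le C/r$.
\item[(iii)] Every positive Jacobi field on $M$ satisfies $\sup\le C\inf$ on $T_L(r,y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that (i) fails with $L=C=r_0=j$, and pass to a limit as in lemma \ref{limits}. The limit of the sets $T_8$ lies in the interior of a compact connected smooth domain in $M_\infty$ that avoids the axis. The Poincar\'e inequality on that domain and smooth convergence give a contradiction. Once $L$ is fixed, (ii) and (iii) follow in the same way, using the local Harnack inequality.
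\end{proof}

Iterating (iii), we find $p$ such that every positive Jacobi field $\psi$ satisfies
\begin{equation}\label{chain}
C^{-1}\Big(\frac r{r'}\Big)^p\le\frac{\psi(X)}{\psi(X')}\le C\Big(\frac{r'}r\Big)^p
\qquad\text{for }X\in T(r,y),\ X'\in T_8(r',y),\ r_0\le r\le r' .
\end{equation}
After increasing $p$ and $C$, the same holds for positive solutions of \eqref{linear}.

For active $(r,y)$ and $r'\ge r$, put
\[
a(r,y)=\sup_{T(r,y)}\nu,\qquad Q(r,r',y)=\frac{a(r,y)}{a(r',y)} .
\]
Both are defined to be zero if $(r,y)$ is not active. The next lemma improves \eqref{chain} on average. The exponent $m/2$ is the threshold for square integrability on horizontal slices.

\begin{lemma}\label{average}
There are $\kappa<m/2$ and $C$ such that, for large $R$, for $r\le r'\le R$, and for every interval $I\subset\{R/2\le|y|\le3R/2\}$ of length at least $r'$,
\[
\frac1{|I|}\int_IQ(r,r',y)\,dy\le C\Big(\frac{r'}r\Big)^\kappa .
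\]
\end{lemma}

\begin{proof}
By lemma \ref{boxes}(iii), we may assume that $r'/R$ is smaller than any fixed constant.

\emph{Step 1: Jacobi fields on the cylinder.} Let $\psi$ be a positive Jacobi field on the regular part of a tangent cone $\Cone\times\R$. Let $\bar\psi(r,y)$ be the integral of $\psi(r\,\cdot,y)$ over $\Gamma$ against the normalized positive eigenfunction for $\mu_1$. It is comparable to $\psi$ by the Harnack inequality, and
\begin{equation}\label{reduced}
\bar\psi_{rr}+\frac{m-1}r\bar\psi_r+\frac{\mu_1}{r^2}\bar\psi+\bar\psi_{yy}=0 .
\end{equation}
Let $g(r)=\int_{-\pi/2}^{\pi/2}\bar\psi\cos y\,dy$. Since $\bar\psi>0$, integration by parts gives
\[
g''+\frac{m-1}rg'+\frac{\mu_1}{r^2}g\le g .
\]
Fix $\kappa_0\in(\gamma_2,m-2)$, so that $\mu'=\kappa_0(m-2-\kappa_0)<\mu_1$. For $r^2\le\mu_1-\mu'$ we get $g''+(m-1)g'/r+\mu'g/r^2\le0$. This says that $r^{\kappa_0}g$ is a concave function of $\tau=r^{2\kappa_0-m+2}$. A positive concave function on $(0,\tau_1]$ is bounded on $(0,\tau_1/2]$ by twice its value at $\tau_1/2$. Together with the Harnack inequality, this gives
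\begin{equation}\label{cone}
\int_{-1}^1\bar\psi(r,y)\,dy\le Cr^{-\kappa_0}\bar\psi(1,0),\qquad0<r\le1 .
\end{equation}

\emph{Step 2: the case $n=8$.} By (M4) we can take $\kappa_0=13/4$. The links of the tangent cones form a smoothly compact family, so the constant in \eqref{cone} is uniform.

We claim that there is $C_1$ with the following property. For every integer $\Lambda\ge2$ there is $\Lambda_1\ge2$ such that, for large $R$,
\begin{equation}\label{onestep}
\int_JQ(s,\Lambda s,y)\,dy\le C_1\Lambda^{13/4}|J|
\end{equation}
whenever $J\subset\{|y|\ge R/4\}$ is an interval of length $\Lambda s\le R$ that contains a point $y$ with $(s/\Lambda_1,y)$ active. Indeed, fix $\Lambda$, and take a sequence of such intervals with $\Lambda_1,R\to\infty$. Rescale by $\Lambda s$ about the center of $J$. The limit meets the axis, so it is a tangent cone by lemma \ref{limits}. After normalization, $\nu$ converges to a positive Jacobi field. Thus \eqref{cone} gives \eqref{onestep} far out in the sequence, with $C_1$ independent of $\Lambda$.

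Put $s_i=\Lambda^i\Lambda_1r$, and take nested partitions of $\R$ into intervals of lengths $s_i$. Let $U_i$ be the union of the intervals of length $s_i$ that contain some $y\in I$ with $(r,y)$ active. Then $U_i\subset U_{i+1}$. Suppose that $s_{i+1}\le r'$. On each interval of $U_{i+1}$, the function $Q(s_{i+1},r',\cdot)$ varies by at most a factor $C_2$ independent of $\Lambda$, by lemma \ref{boxes}(iii). So \eqref{onestep} gives
\[
\int_{U_i}Q(s_i,r',y)\,dy\le C_1C_2\Lambda^{13/4}\int_{U_{i+1}}Q(s_{i+1},r',y)\,dy .
\]
Fix $\Lambda$ with $C_1C_2\le\Lambda^{1/12}$, and iterate. The passages from $r$ to $s_0$, and from the last $s_i$ to $r'$, cost a fixed constant by \eqref{chain}. The same inequality covers the case $r'<s_0$. This proves the lemma with $\kappa=10/3<7/2$.

\emph{Step 3: $v_-$ is regular at infinity.} Fix $\kappa\in(\gamma_1,(m-2)/2)$ and a large $\Lambda$. It suffices to prove the pointwise bound
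\begin{equation}\label{pointwise}
Q(r,\Lambda r,y)\le\Lambda^\kappa
\end{equation}
when $R$ is large, $r/R$ is small and $R/2\le|y|\le3R/2$.

Suppose that \eqref{pointwise} fails at pairs $(r_j,y_j)$, with $R_j\to\infty$ and $r_j/R_j\to0$. Choose $K_j\to\infty$ with $K_jr_j/R_j\to0$. If it also fails at some $(r,y)$ with $r\le r_j/2$ and $|y-y_j|\le K_jr_j$, replace $(r_j,y_j)$ by that pair, and repeat. The height changes by $o(R_j)$ in total. The process stops, because the active radii are bounded below.

Now rescale by $r_j$ about $y_je$. We obtain a limit $M_\infty$, a positive Jacobi field $\psi$, and points $X,X'$ in the closed boxes of radii $1$ and $\Lambda$ at height $0$, such that $\psi(X)\ge\Lambda^\kappa\psi(X')$. For large $\Lambda$ this contradicts the estimate
\begin{equation}\label{slow}
\psi(X)\le C\Lambda^{\gamma_1}\psi(X'),\qquad C=C(\Cone),
\end{equation}
which we now prove.

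Suppose that $M_\infty=S\times\R$. The manifold $S$ has one end, asymptotic to a cone with connected link. Its weight $\psi_S^2$ is comparable to $|x|^{-2\gamma_1}$, with $2\gamma_1<m$. So the weighted manifold $S\times\R$ satisfies volume doubling and the Poincar\'e inequality, and hence the scale invariant Harnack inequality \cite{GS}. The positive weighted harmonic function $\psi/\psi_S$ is therefore constant, and \eqref{slow} follows.

Suppose that $M_\infty=\Cone\times\R$. By the choice of $(r_j,y_j)$, we have $\psi=O(|x|^{-\kappa})$ near the axis, locally uniformly in $y$. Put $\phi=r^{\gamma_1}\bar\psi$ and $\beta=1+\gamma_2-\gamma_1$. By \eqref{reduced}, $\dv(r^\beta D\phi)=0$ in the half-plane $r>0$. Interior estimates give $r^\beta|D\phi|=O(r^{\gamma_2-\kappa})$, so there is no flux through $r=0$. Hence the $r^\beta$-weighted mean of $\phi$ over half-discs centered at the origin does not depend on the radius.

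At radius $1$, this mean is at least $\psi(X)/C$. At radius $\Lambda$, it is at most $C\Lambda^{\gamma_1}\psi(X')$, by the rescaled form of \eqref{cone} with $\kappa_0<\gamma_2+2$. This proves \eqref{slow}.
\end{proof}

We now show that little information travels along the axis. Write
\[
Z(\rho,K)=M\cap\{|x|\le\rho,\ |y-y_0|\le K\rho\},
\]
and call the part where $|x|=\rho$ its \emph{side}. In the next two lemmas $R$ is large, and the interval $|y-y_0|\le K\rho$ lies in $\{R/2\le|y|\le3R/2\}$.

\begin{lemma}\label{decay}
Let $K\ge1$, and let $z$ solve \eqref{linear}, with $z\le1$ on $Z(\rho,K)$ and $z\le0$ on its side. Then
\[
z\le CK^Ce^{-K/C}\Big(\frac\rho{|x|}\Big)^C\quad\text{on }Z(\rho,1).
\]
\end{lemma}

\begin{proof}
We may assume that $K$ is large and that $Z(\rho,1)$ is nonempty. Let $h=\max(z,0)$ on $Z(\rho,K)$, extended by zero to $|x|>\rho$. It is a subsolution of \eqref{linear} for $|y-y_0|<K\rho$. Define
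\begin{gather*}
E(\ell)=\int_{M\cap\{|y-y_0|<\ell\}}\nu^2|\nabla h|^2,\qquad
d(r,y)=\frac1r\int_{T_L(r,y)}\nu^2|\nabla h|^2,\\
k(y)=\int_{\{f=y\}}\nu^2h^2\,\frac{|Df|}{W_f}\,d\mathcal H^{m}.
\end{gather*}
All sums below run over radii in $\{16\rho,8\rho,4\rho,\dots\}$ that are active at height $y$.

The sets $T_8(r,y)$ and $T_8(2r,y)$ overlap in area at least $r^n/C$, and $h_{16\rho,y}=0$. Apply lemma \ref{boxes} to consecutive means, and the local maximum principle for subsolutions on the smallest box. This gives
\begin{equation}\label{sup}
\sup_{T(r,y)}h\le C\sum_{r'\ge r}\frac{(r')^{1-m/2}\,d(r',y)^{1/2}}{a(r',y)} .
\end{equation}
By \eqref{MSE} and the divergence theorem, the integral of $|Df|/W_f$ over $\{f=y\}\cap\{|x|<2r\}$ is at most $Cr^m$. Hence
\begin{equation}\label{slice}
k(y)^{1/2}\le C\sum_ra(r,y)\,r^{m/2}\sup_{T(r,y)}h\le C\,\Theta(y)\Big(\sum_rd(r,y)\Big)^{1/2},
\end{equation}
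where
\[
\Theta(y)=\sum_{r\le r'}Q(r,r',y)\Big(\frac r{r'}\Big)^{m/2}r' .
\]
Since $\kappa<m/2$, lemma \ref{average} bounds the mean of $\Theta$ by $C\rho$ on every interval of length $16\rho$ in our range. So $\Theta\le2C\rho$ on at least half of each such interval. We call these heights \emph{good}.

For a Lipschitz cutoff $\eta(y)$, the Caccioppoli inequality and the coarea formula give
\begin{equation}\label{cacc}
\int_M\eta^2\nu^2|\nabla h|^2\le4\int\eta'(y)^2k(y)\,dy .
\end{equation}
Put $b=(32L+16)\rho$, and let $\ell+b\le K\rho$. In each of the two intervals $\ell\le|y-y_0|\le\ell+b$, take the middle subinterval of length $16\rho$. Let $\eta$ fall from $1$ to $0$ across these subintervals, with $|\eta'|\le1/\rho$ and with $\eta'=0$ except at good heights.

A point of $M$ belongs to $T_L(r,y)$ for a bounded number of our radii $r$. For each of them, it does so on a set of heights of measure at most $2Lr$. So \eqref{slice} and \eqref{cacc} give
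\[
E(\ell)\le C\big(E(\ell+b)-E(\ell)\big).
\]
By iteration, $E(b)\le Ce^{-K/C}E(K\rho/2)$.

It remains to bound $E(K\rho/2)$. Since $h\le1$, the first inequality in \eqref{slice} gives $k(y)\le Ca(16\rho,y)^2\rho^m$ at good heights. Two applications of \eqref{chain} give $a(16\rho,y)\le CK^Ca(16\rho,y_0)$. Using \eqref{cacc} with $\ell=K\rho/2$, we conclude that
\[
E(b)\le CK^Ce^{-K/C}a(16\rho,y_0)^2\rho^{m-1}.
\]
For $|y-y_0|\le\rho$ we have $d(r',y)\le E(b)/r'$. The lemma now follows from \eqref{sup} and \eqref{chain}.
\end{proof}

\begin{lemma}\label{section}
For every $\varepsilon>0$ there is $K\ge1$ with the following property. Let $z$ solve \eqref{linear}, with $z\le\alpha$ on the side of $Z(\rho,K)$ and $z\le\alpha+\omega$ on $Z(\rho,K)$, where $\omega>0$. Then $z\le\alpha+\varepsilon\omega$ on $Z(\rho,K)\cap\{y=y_0\}$.
\end{lemma}

\begin{proof}
Normalize $\alpha=0$ and $\omega=1$. Put $K_i=2^iK$, $\rho_0=\rho$, $\rho_{i+1}=\rho_i/K_{i+1}$ and $c_0=0$. Suppose that $z\le c_i$ on the side of $Z(\rho_i,K_i)$. Lemma \ref{decay}, applied to $z-c_i$, gives
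\[
z\le c_{i+1}:=c_i+C(K_iK_{i+1})^Ce^{-K_i/C}\quad\text{on }Z(\rho_i,1)\cap\{|x|\ge\rho_{i+1}\}.
\]
This set contains the side of $Z(\rho_{i+1},K_{i+1})$, so the induction continues. The sets obtained cover the slice $y=y_0$, which avoids the axis. For large $K$ we have $\sup c_i\le\varepsilon$.
\end{proof}

\begin{proof}[Proof of proposition \ref{harnack}]
The pair $(R,0)$ is active for large $R$. Normalize $z$ so that it is comparable to $1$ on $T_8(R,0)$. By \eqref{chain},
\begin{equation}\label{rough}
C^{-1}(|x|/R)^p\le z\le C(R/|x|)^p\quad\text{on }G=M\cap\{|x|\le R,\ |y-R|\le R/2\}.
\end{equation}
By the maximum principle, it suffices to bound $z$ above and below on the slices $\{|x|\le R,\ y=\pm R\}$. We treat $y=R$; the other slice is the same.

For the lower bound, take $K$ from lemma \ref{section} with $\varepsilon=1/2$, and put $y_0=R$ and $\rho=R/2K$. By \eqref{rough}, $z\ge c>0$ on $G\cap\{|x|\ge\rho\}$. Apply the lemma to $-z$, with $\alpha=-c$ and $\omega=c$. This gives $z\ge c/2$ on the slice.

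For the upper bound, let $X_0=(x_0,y_0)$ maximize $(R/2-|y-R|)^pz$ on $G$, and put $2\ell=R/2-|y_0-R|$. Then $z\le2^pz(X_0)$ on $G\cap\{|y-y_0|\le\ell\}$. Take $K$ from lemma \ref{section} with $\varepsilon=2^{-p-1}$, and put $\rho=\ell/K$. The lemma and \eqref{rough} give
\[
z(X_0)\le C(R/\rho)^p+\tfrac12z(X_0).
\]
(If $|x_0|\ge\rho$, this follows from \eqref{rough} alone.) So $\ell^pz(X_0)\le CR^p$. By the choice of $X_0$, we get $z\le C$ on the slice.
\end{proof}

\begin{proof}[Proof of theorem \ref{B}]
If $v$ is affine, the result is in \cite{BDM}. This covers $n\le7$. Otherwise, after changing both signs if necessary and adding a constant, we may assume that $\inf(\tilde v-v)=0$. Put $v_-=v$ and $v_+=\tilde v$. If they are not equal, then $v_+>v_-$ everywhere by the strong maximum principle.

For $\tau\in[0,1]$, let $f_\tau$ solve \eqref{MSE} on $\{|x|\le R^2\}$ with boundary values $(1-\tau)v_-+\tau v_+$. Then $f_0=v_-$, $f_1=v_+$, and each graph is $R$-admissible. By the implicit function theorem, $f_\tau$ depends smoothly on $\tau$. The derivative $\partial_\tau f_\tau$ solves \eqref{linear} on the graph of $f_\tau$, and it is positive by the maximum principle.

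Fix $x,x'\in\R^n$. For large $R$, the points of all these graphs above $x$ and $x'$ lie in the region of proposition \ref{harnack}. So $\partial_\tau f_\tau(x)\le C\partial_\tau f_\tau(x')$. Integrating in $\tau$ gives
\[
(v_+-v_-)(x)\le C\,(v_+-v_-)(x'),
\]
with $C$ independent of $x$ and $x'$. Taking the infimum over $x'$ gives a contradiction.
\end{proof}

\section{Dynamical stability under bounded perturbations}\label{bounded}

We first show that an ancient flow between two translates of a minimal graph has small average tilt on large scales. This excludes extra sheets, which a nearly vertical graph could otherwise have. We then show that the flow is static, and apply theorem \ref{B}.

\begin{lemma}\label{tilt}
Let $v$ be any entire solution of \eqref{MSE}. Let $u$ solve \eqref{MCF} on $\R^n\times(-\infty,0]$, with $|u-v|\le C_0$. Then, for all $X_0\in\R^{n+1}$, $t_0\le0$ and $R\ge1$,
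\[
I(R):=\int_{t_0-R^2}^{t_0}\int_{M_t\cap B_R(X_0)}q\,d\mu\,dt\le C(n,C_0)R^{n+1}.
\]
\end{lemma}

\begin{proof}
Let $J(R)$ be the same integral with $H^2$ in place of $q$. By \eqref{energy2},
\begin{equation}\label{IJ}
J(R)\le CI(R+1),\qquad J(R)\le CR^{-2}I(2R).
\end{equation}
Let $\chi$ be a cutoff between $B_{R+C_0}(X_0)$ and $B_{R+C_0+1}(X_0)$, and put $\tilde\chi(x)=\chi(x,v(x))$. Then $|D\tilde\chi|\le CW_v$. So $\int|D\tilde\chi|\,dx\le CR^n$, by the area bound for the graph of $v$. By \eqref{algebra},
\[
\int\tilde\chi\,(W_u+W_v)q\,dx=-\int\tilde\chi wH\,dx-\int w\,\xi\cdot D\tilde\chi\,dx .
\]
Integrate in time, and use $|\xi|\le2$, the Cauchy--Schwarz inequality and \eqref{IJ}. For $Y(R)=1+R^{-n-2}I(R)$, this gives
\begin{equation}\label{root}
Y(R)\le CY(R+2C_0+2)^{1/2}.
\end{equation}

Lemma \ref{poly} and the gradient estimate in (F1) give $|Du|\le\exp(C'\langle x\rangle^{2n})$, where $C'$ depends on $v$ and $C_0$. Hence, for fixed $X_0$, $\log Y(R)$ grows at most polynomially. Iterating \eqref{root} therefore gives $Y\le C^2$. Thus $I(R)\le CR^{n+2}$ and $J(R)\le CR^n$.

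Finally, integrate \eqref{L2} over $[t_0-R^2,t_0]$, with $g(s)=s$ and with $\zeta$ a cutoff between $B_R(X_0)$ and $B_{2R}(X_0)$. Since $0\le F\le CR^n$,
\[
I(R)\le CR^n+C\big(I(2R)J(2R)\big)^{1/2}+CR^{-1}I(2R)+CR^{n+1}\le CR^{n+1}.\qedhere
\]
\end{proof}

\begin{proposition}\label{static}
Let $u$ and $v$ be as in lemma \ref{tilt}. If the second fundamental form of the graph $\Sigma$ of $v$ tends to zero at infinity, then $u_t\equiv0$.
\end{proposition}

\begin{proof}
We first show that $u_t\to0$ as $|x|\to\infty$, uniformly in $t$. Fix a large $R\ge C_0$. Let $X_0=(x_0,u(x_0,t_0))$, with $|x_0|$ large in terms of $R$. Since $\Sigma$ is minimizing, in $B_{4R}(X_0)$ it is smoothly close to a single hyperplane, with normal $P=N_v(x_0)$. By the Harnack inequality, $\nu_v$ is comparable to $\nu_0=\nu_v(x_0)$ on $\Sigma\cap B_{2R}(X_0)$. The constants here and below do not depend on $R$.

By lemma \ref{tilt} and \eqref{area}, lemma \ref{epsreg} applies at scale $R$. So on a parabolic ball of radius comparable to $R$, the flow is the graph of a function $\varphi$ over $P^\perp$. Write $\Sigma\pm C_0e$ there as graphs of functions $\varphi_\pm$. Vertical translation has normal speed $\nu_v$, so
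\[
0\le\varphi-\varphi_-\le\varphi_+-\varphi_-\le C\nu_0 .
\]
The difference $\varphi-\varphi_-$ solves a linear, uniformly parabolic equation whose coefficients have scale invariant bounds. Hence, at the center,
\[
|\varphi_t|\le C\nu_0R^{-2},\qquad|D\varphi-D\varphi_-|\le C\nu_0R^{-1}.
\]
For large $R$, the second bound gives $\nu_u\ge\nu_0/C$. The first then gives $|u_t(x_0,t_0)|=|H|/\nu_u\le CR^{-2}$, as required.

Together with (F1), this shows that $\delta=\sup u_t$ is finite. Suppose that $\delta>0$, and choose $(x_j,t_j)$ with $u_t(x_j,t_j)\to\delta$. The points $x_j$ are bounded. A subsequence of $u(\cdot,t_j+\cdot)$ converges on $\R^n\times(-\infty,0]$ to a solution $u^\infty$, and $u^\infty_t$ attains its maximum $\delta$ at time $0$.

The function $u^\infty_t$ solves a linear parabolic equation with no zeroth order term. By the strong maximum principle, $u^\infty_t\equiv\delta$. This contradicts $|u^\infty-v|\le C_0$. So $u_t\le0$, and the same argument gives $u_t\ge0$.
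\end{proof}

\begin{proof}[Proof of theorem \ref{C}]
(i) If $v$ is not affine, lemma \ref{boxes}(ii) with $v_\pm=v$ gives $|A|\le C/|x|$ on $\Sigma$ for large $|x|$. So proposition \ref{static} applies in all cases, and $u$ is an entire solution of \eqref{MSE}. By theorem \ref{B}, $u-v$ is constant.

(ii) The bound on $u-v$ is lemma \ref{trap}. Let $t_j\to\infty$. By (F1), a subsequence of $u(\cdot,t_j+\cdot)$ converges in $C^\infty_{loc}(\R^n\times\R)$ to an eternal solution with the same bound. By (i), applied up to an arbitrary time, this solution is $v+c$ for a constant $c$. Hence $u(\cdot,t_j)-u(0,t_j)\to v-v(0)$ along the subsequence. This limit is the same for every sequence, which proves the convergence.
\end{proof}

\end{document}
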